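\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\s{\sigma}
\def\ZZ{\mathbb Z}
\def\F{\mathcal F}
\def\bA{\mathbf A}
\def\bB{\mathbf B}
\def\bC{\mathbf C}
\def\bE{\mathbf E}
\def\SOP{\mathrm{SOP}}
\def\TP{\mathrm{TP}}
\def\IP{\mathrm{IP}}

\title{On generic automorphisms and the strong order hierarchy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how high in Shelah's strong order hierarchy a theory can lie if the class of its models with an automorphism has a model companion. Such a theory can have the strong order property, together with $\TP_2$ and every other property witnessed by forbidding homomorphic images of finitely many finite structures, but it cannot have the fully finite strong order property. The positive half comes from a general construction which shows, for instance, that the limit of every free amalgamation class in a finite relational language is a reduct of a structure whose generic automorphisms are axiomatizable.
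\end{abstract}

\maketitle

\section*{Introduction}

Let $T$ be a model complete theory and $T_\s$ the theory of its models with a distinguished automorphism. When $T_\s$ has a model companion, this companion is denoted by $TA$ and one says that $TA$ exists. The basic example is $ACFA$ \cite{CH}. It was followed by the companions for ordinary differential fields \cite{Bu} and, in the work of Le\'on S\'anchez \cite{LS}, for partial differential fields. In these cases the existence of $TA$ is what makes the general theory of Chatzidakis and Pillay \cite{CP} available. Behind them lies the problem of describing the theories for which $TA$ exists.

For stable theories, Baldwin and Shelah gave a necessary and sufficient condition \cite{BS}. Outside stability several obstructions are known. Kikyo showed that $TA$ does not exist if $T$ is unstable and either $T$ is dependent or $T_\s$ has the amalgamation property \cite{Ki}. Kikyo and Shelah showed that it does not exist if $T$ has the strict order property \cite{KS}. They also report Hrushovski's negative results for $ACFA$ and for pseudofinite fields; see \cite{BK1}, \cite{BK2} for recent work on PAC fields. Companions for ordered structures have been obtained by placing further axioms on the automorphism \cite{KT}, \cite{LP}, which we do not allow here. Kikyo and Pillay conjectured that $TA$ exists only for stable $T$ \cite{KP}, and Kikyo and Shelah read their theorem as saying that such theories are low in the hierarchy of classification theory.

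In this paper we ask how low they must be. Between the strict order property and simplicity lies Shelah's hierarchy \cite{Sh}:
\begin{gather*}
\text{strict order}\ \Rightarrow\ \text{fully finite strong order}\ \Rightarrow\ \text{strong order}\\
\Rightarrow\ \cdots\ \Rightarrow\ \SOP_4\ \Rightarrow\ \SOP_3\ \Rightarrow\ \text{not simple}.
\end{gather*}
We find the exact point at which it begins to obstruct $TA$ (Theorem~\ref{threshold}). If a \emph{formula} defines an acyclic graph with an infinite chain, then $TA$ does not exist. On the other hand, there is a theory for which $TA$ exists and in which a \emph{partial type} in two single variables defines such a graph. The same theory has $\TP_2$, the $k$-independence property for all $k$, and every property witnessed by forbidding homomorphic images of finitely many finite structures. For each $n\geq 3$ there is also an example with $\SOP_n$ and without $\SOP_{n+1}$. Thus the conjecture of \cite{KP} is false even when stability is weakened to simplicity, $\mathrm{NTP}_2$, $\mathrm{NSOP}_n$ or $k$-dependence.

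The examples come from our main result, Theorem~\ref{main}. It applies to the theory $T_0$ of the limit of any free amalgamation class in a finite relational language, to the integer Urysohn spaces of finite diameter, to generic structures with finitely many forbidden homomorphic images, and to countable superpositions of these. Each such $T_0$ has an expansion $T$ by new sorts for which $TA$ exists. The expansion adds no $\emptyset$-definable relation to the old sort, excludes no automorphism of it, and does not change the level of the theory in the $\SOP_n$ hierarchy. Some expansion is necessary, since $T_0A$ does not exist when $T_0$ is unstable.

The axiomatizations in \cite{CH} and \cite{LS} describe, uniformly in parameters, when an equation can be solved. We instead build into $T$ witnesses to the fact that an equation \emph{cannot} be solved. These are elements $d$ of auxiliary sorts on which $\s$ agrees with a successor function $s$. Their meaning is enforced by colourings: if a colouring always distinguishes $x$ from $t(x)$, then no automorphism sends $x$ to $t(x)$. This device only controls periodic elements. The key step, Proposition~\ref{periodic}, is that periodic elements account for all existential formulas, and that they continue to do so after the witnesses and colourings have been added. We can then carry out a Morleyization of $T_\s$ using symbols of $T$ alone.

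Several ingredients have earlier sources. Generic predicates are studied in \cite{CP}, and generic colourings subject to local rules appear, for another purpose, in \cite{Ch}. That extra structure can prevent the amalgamation of automorphisms is known from the examples surveyed in \cite{Ki2}. Proposition~\ref{forb} is a version of a construction from \cite{CSS} and \cite{HN}. The negative half of Theorem~\ref{threshold} uses the formula of Kikyo and Shelah, with a chromatic number argument in place of transitivity.

Section 1 introduces the classes we start from. Section 2 studies the auxiliary sorts and colourings, and Section 3 constructs the model companion. Section 4 compares $T$ with $T_0$, and Section 5 locates the threshold.

\section{Combinatorial preliminaries}

Structures may be many-sorted, and all sorts are nonempty. Remark~\ref{onesort} explains how to return to one sort. Single letters may denote tuples. Given a language $L$, we obtain $L_\s$ by adding $\s$ and $\s^{-1}$ on each sort. Given an $L$-theory $U$, the theory $U_\s$ says in addition that these are mutually inverse automorphisms.

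\subsection{Order properties}

Let $p(x,y)$ be a formula or a partial type. An \emph{infinite chain} for $p$ is a sequence $(a_i)_{i<\omega}$ with $p(a_i,a_j)$ for all $i<j$. A \emph{cycle of length $n$} is a sequence $(b_i)_{i\in\ZZ/n\ZZ}$ with $p(b_i,b_{i+1})$ for all $i$. Both are sought in a sufficiently saturated model.

A complete theory has $\SOP_n$, for $n\geq3$, if some formula has an infinite chain and no cycle of length $n$. It has the \emph{strong order property} if some partial type has an infinite chain and no cycles at all. It has the \emph{fully finite strong order property} if this is true of a formula.

\begin{fact}[see \cite{CT}, Proposition 2.3]\label{cyclic}
A complete theory does not have $\SOP_n$ if and only if, for every indiscernible sequence $(a_i)_{i<\omega}$ of possibly infinite tuples, $tp(a_0,a_1)$ has a cycle of length $n$.
\end{fact}

Let $\F$ be a set of finite structures in a finite relational language $L$. An $L$-structure is \emph{$\F$-free} if no member of $\F$ maps homomorphically to it.

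\begin{definition}
Let $\bA$ be an $\F$-free structure. A theory \emph{exhibits} $(\bA,\F)$ if one of its models defines an $\F$-free $L$-structure to which $\bA$ maps homomorphically.
\end{definition}

For $\bA=(\omega,<)$, taking $\F$ to consist of the directed $n$-cycle gives $\SOP_n$, and taking all directed cycles gives the fully finite strong order property. For $\TP_2$, let $\bA$ have points $a_{ij}$ and $b_f$, for $i,j<\omega$ and $f\colon\omega\to\omega$, with relations $E(b_f,a_{if(i)})$ and $I(a_{ij},a_{ij'})$ for $j\neq j'$, and forbid $E(x,y)\wedge E(x,y')\wedge I(y,y')$. For the $k$-independence property $\IP_k$, use two $(k+1)$-ary relations, one for a formula and one for its negation, and forbid that they hold of the same tuple. In the last two cases $\F$ is again finite.

\subsection{Local theories}

Let $H$ be a consistent one-sorted universal theory in a finite relational language, with no symbols of arity zero. It has \emph{strong amalgamation} if any two models that agree on their (possibly empty) intersection are substructures of a model on their union. It has \emph{free amalgamation} if this can always be done without adding relations.

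\begin{definition}\label{local}
We call $H$ \emph{local} if it has strong amalgamation and satisfies one of the following.
\begin{enumerate}
\item[(F)] $H$ has free amalgamation.
\item[(H)] $H$ consists of universal Horn sentences without equality, and there is $r\geq1$ with this property: whenever $\bot$ or a formula $R(u)$ follows from $H$ and a set $\Phi$ of formulas of the form $R'(v)$, it follows from $H$ and at most $r$ members of $\Phi$.
\end{enumerate}
\end{definition}

Case (F) includes hypergraphs, $K_n$-free graphs and Henson's classes of digraphs. Case (H) includes the metric spaces with distances in $\{0,1,\dots,n\}$, in the language with relations ``$d(x,y)\leq k$'' for $1\leq k<n$. Here every consequence comes from a path with fewer than $n$ edges. Partial orders satisfy everything in (H) except the bound $r$.

\begin{proposition}\label{forb}
Let $\F$ be a finite set of finite connected $L$-structures, each containing a related tuple. There is a local theory $H_\F$, in a language containing $L$, such that the $L$-reducts of its models are exactly the $\F$-free structures.
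\end{proposition}

\begin{proof}
Let $r\geq1$ bound the number of related tuples in the members of $\F$. Consider the primitive positive $L$-formulas $\psi$ without equality that have between $1$ and $r$ atoms, in which each variable occurs in an atom, and in which each connected component has a free variable. Up to renaming there are finitely many. Introduce a symbol $R_\psi$ for each, identifying $R\in L$ with the symbol for $R(x_1,\dots,x_k)$. For an $L$-structure $\bE$, let $\bE^*$ be the expansion in which $R_\psi$ is defined by $\psi$. Let $H_\F$ consist of the universal Horn sentences without equality that hold in $\bE^*$ for every $\F$-free $\bE$.

Given a set $\Phi$ of formulas $R_\psi(u)$ about some set of points, form an $L$-structure $\widehat\Phi$ by adding fresh witnesses to $\psi(u)$ for each member of $\Phi$. Any assignment satisfying $\Phi$ in some $\bE^*$ extends to a homomorphism $\widehat\Phi\to\bE$, and $\widehat\Phi^*$ satisfies $\Phi$. Hence $\bot$ follows from $H_\F\cup\Phi$ exactly when $\widehat\Phi$ is not $\F$-free, and otherwise $R_\psi(u)$ follows exactly when $\widehat\Phi\models\psi(u)$. Either reason involves at most $r$ members of $\Phi$. Applying this to the atomic formulas true in a model $\bB$ of $H_\F$, we get an $\F$-free structure $\widehat\bB$ such that $\bB$ is a substructure of $\widehat\bB^*$. This proves the statement about reducts.

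For strong amalgamation, let $\bB_1$ and $\bB_2$ meet in $\bC$, and let $\bE$ be the union of $\widehat\bB_1$ and $\widehat\bB_2$, taken disjoint over $\bC$. Suppose $\bE\models\psi(u)$ with $u$ in $\bB_1$, and fix witnesses. If some atoms of $\psi$ are not satisfied inside $\widehat\bB_1$, let $\psi'$ be their conjunction, with the variables sent outside $\bC$ quantified. These variables are sent into $\widehat\bB_2\setminus\bC$, so they are bound in $\psi$ and occur in no other atom. Thus every component of $\psi'$ has a free variable. The corresponding instance of $R_{\psi'}$ holds in $\bB_2$, hence in $\bC$ and in $\bB_1$. So $\widehat\bB_1\models\psi(u)$. It follows that $\bB_1$, and likewise $\bB_2$, is a substructure of $\bE^*$.

The same splitting shows that a connected member of $\F$ that maps to $\bE$ maps either to $\widehat\bB_2$ (if $\psi'$ has a component without free variables) or to $\widehat\bB_1$. Hence $\bE$ is $\F$-free and $\bE^*\models H_\F$.
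\end{proof}

\subsection{Adjoining infinite orbits}\label{graft}

We describe how to copy infinite orbits from one structure into another. Let $\tau$ be a permutation of a set $N$, and $A$ a $\tau$-invariant subset outside which all orbits are infinite. Let $B\subseteq N$ be finite, and put $B_p=\bigcup_{|i|\leq p}\tau^iB$. Fix $q\geq1$ such that $|i|\leq q$ whenever $\tau^iu=v$ with $u,v\in B\setminus A$. Let $O$ be a $\tau$-invariant subset of $N\setminus A$ containing $B\setminus A$.

Now let $\s$ be a permutation of a set $M$, let $m\neq0$ and let $p\geq q$. Suppose that $B_p\cap A$ has been identified with a subset of $M$ in such a way that $\s^mu=\tau u$ whenever $u,\tau u\in B_p\cap A$. Put
$$M'=M\sqcup\big((\ZZ\times O)/{\sim}\big),\qquad (j+m,u)\sim(j,\tau u),$$
extend $\s$ by $\s(j,u)=(j+1,u)$, and identify $u\in O$ with $(0,u)$. We call $M'$ a \emph{graft of depth $p$}. It contains $B_p$, and by construction
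\begin{gather}
\s^{mi}u=\tau^iu\quad\text{for }u\in B\text{ and }|i|\leq p,\label{one}\\
\text{if }u,v\in B\setminus A\text{ and }\s^ju=v,\text{ then }j=mi\text{ with }|i|\leq q.\label{two}
\end{gather}

The next lemma is the only use we make of conditions (F) and (H) in constructing the model companion.

\begin{lemma}\label{base}
Let $H$ be local, $(N,\tau)\models H_\s$, $A$ and $B$ as above, and $O$ the union of the orbits that meet $B\setminus A$. There is $p$ such that the following hold for every graft $M'$ of depth at least $p$ on a model $(M,\s)$ of $H_\s$.
\begin{enumerate}
\item[(i)] The structure on $M$ extends to a $\s$-invariant model of $H$ on $M'$.
\item[(ii)] If $M$ and $N$ induce the same structure on $B_p\cap A$, then the extension can be chosen to agree with $N$ on $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume (F). For (i), give all new points the structure of one fixed one-point model, and add no other relations.

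For (ii), take $p=4q$. A \emph{chart} is a set $\s^jB_q$ with the structure transported from $N$. Each chart agrees with $M$ on their intersection. If $\s^jB_q$ and $\s^{j'}B_q$ share a point outside $M$, then $j'-j=mi$ with $|i|\leq3q$, by \eqref{one} and \eqref{two}. Since $\s^{mi}=\tau^i$ on $B_q$ and $\tau$ is an automorphism, any two charts agree on their intersection.

Call two points adjacent if both lie in $M$ or both lie in one $\s^jB$. A clique not contained in $M$ contains a point $\s^ju$ with $u\in B\setminus A$, and then by \eqref{two} it lies in the chart $\s^jB_q$. Declare $R(u)$ true when the entries of $u$ form a clique and $R(u)$ holds in $M$ or in a chart. This structure is $\s$-invariant, and each clique is a substructure of $M$ or of a chart. In particular $M$ and $B$ have the required structures.

Recall that a structure is irreducible if any two of its points occur together in a related tuple. Irreducible substructures of $M'$ are cliques, so they satisfy $H$. Every other finite substructure is a free amalgam of two smaller ones. By induction all finite substructures satisfy $H$, and so does $M'$.

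Assume (H). For (i), take the relations on $M'$ that follow from $H$ and the relations true in $M$.

For (ii), take $p=rq$, and give each $\s^jB$ the structure transported from $B$. Let $\Phi$ consist of the relations true in $M$ or in some $\s^jB$, and take the relations on $M'$ that follow from $H\cup\Phi$. They are $\s$-invariant. We must check that $\bot$ does not follow, and that no new relation on $M$ or $B$ follows. By the bound in (H), it suffices to find, for each set $J$ of at most $r+1$ integers, a model of $H$ having $M$ and all $\s^jB$, $j\in J$, as substructures.

Join $j,j'\in J$ if $\s^jB$ and $\s^{j'}B$ share a point outside $M$. Let $J'$ be a connected component and $j_0\in J'$. By \eqref{two}, each member of $J'$ is $j_0+mi$ with $|i|\leq rq$. Thus $Y=\bigcup_{j\in J'}\s^jB$ lies in $\s^{j_0}B_p$, and we give it the structure transported from $N$. By \eqref{one} this induces the right structure on each $\s^jB$, and it agrees with $M$ on $Y\cap M$. The sets $Y$ for distinct components are disjoint outside $M$, so strong amalgamation gives the desired model.
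\end{proof}

\section{Tags and colourings}

Fix a countable family $(H_i)_{i\in I}$ of local theories in pairwise disjoint languages on one sort $X$, the \emph{base sort}. Put $U_0=\bigcup_iH_i$.

We will add further sorts, called \emph{tag sorts}. Each carries a permutation $s$ without finite orbits, with $s$ and $s^{-1}$ in the language. On $X$ we read $s$ as the identity. A \emph{twist} of a finite product of sorts is a map
$$t(x_1,\dots,x_k)=\big(s^{l_1}x_{\lambda(1)},\dots,s^{l_k}x_{\lambda(k)}\big),$$
where $\lambda$ is a permutation respecting sorts, and where the integers $l_i$ have nonzero sum along some cycle of $\lambda$ consisting of tag coordinates. A twist is a permutation without fixed points.

\begin{definition}
A \emph{coloured extension} of $U_0$ is a universal theory $U$ obtained by adding the following.
\begin{enumerate}
\item Countably many tag sorts. Each is the domain of finitely many further unary function symbols, called \emph{projections}, with values in any sorts and subject to no axioms.
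\item Countably many \emph{colourings} $c$, each with a \emph{level} in $\omega$. A colouring consists of three relation symbols that partition a finite product of sorts, and we write it as a map to $\{1,2,3\}$. It is subject to one further axiom,
$$\forall x\,\big(\chi_c(x)\to c(x)\neq c(t_cx)\big),$$
where $t_c$ is a twist and $\chi_c$ is a quantifier free formula in which all colourings have lower level than $c$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{colour}
Let $\s$ and $t$ be commuting permutations of a set $Z$, and $Y$ a $\s$-invariant subset. Suppose that $tx$ is not in the $\s$-orbit of $x$ for any $x\in Y$. Let $c$ be a $\s$-invariant partial map from $Z$ to $\{1,2,3\}$ such that $c(x)\neq c(tx)$ whenever $x\in Y$ and both values are defined. Then $c$ extends to a total map with the same properties.
\end{lemma}

\begin{proof}
Join the orbit of $x$ to that of $tx$, for each $x\in Y$. This graph has no loops and has degree at most two, so any proper partial $3$-colouring extends greedily.
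\end{proof}

Let $U$ be a coloured extension, in a language $L$. An element $e$ of a model of $U_\s$ is \emph{periodic} if $\s^ke=s^le$ for some $k\geq1$ and $l\in\ZZ$. A \emph{periodic formula} is one of the form
\begin{equation}\label{perform}
\exists y_1\dots y_n\Big(\bigwedge_i\s^{k_i}y_i=s^{l_i}y_i\ \wedge\ \theta(y,z)\Big),
\end{equation}
where $k_i\geq1$ and $\theta$ is a quantifier free $L_\s$-formula.

A colouring constrains all powers of $\s$ at once, so we have to treat these powers together. For $m\neq0$, let $M^{[m]}$ and $\psi^{[m]}$ be the results of replacing $\s$ by $\s^m$ in a structure $M$ and a formula $\psi$. Let $C(U)$ be the set of sentences that hold in $M^{[m]}$ for every existentially closed model $M$ of $U_\s$ and every $m\neq0$. Every model of $U_\s$ extends to a model of $C(U)$, and if $\phi\in C(U)$ then $\phi^{[m]}\in C(U)$.

\begin{proposition}\label{periodic}
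Let $N\models U_\s$, and let $\psi(z)$ be an existential $L_\s$-formula with $N\models\psi(a)$. Then there is a periodic formula $\rho(z)$ such that $N\models\rho(a)$ and $C(U)\vdash\forall z\,(\rho\to\psi)$.
\end{proposition}

\begin{proof}
Write $\tau$ for the automorphism of $N$. Let $\psi$ be $\exists x\,\phi(x,z)$ with $\phi$ quantifier free, and let $N\models\phi(b,a)$. Let $A$ be the closure of the entries of $a$ and all periodic elements of $N$ under the function symbols of $L_\s$.

\smallskip
\emph{Choice of $\rho$.} Consider a finite set $B\subseteq N$, a finite set $I_0\subseteq I$, and sets $W_c$ of tuples from $B$, empty for all but finitely many colourings $c$. Say that these data \emph{cover} an instance $\xi(w)$ of a quantifier free formula if:
\begin{itemize}
\item $B$ contains the entries of $w$ and the values at $w$ of all subterms of $\xi$;
\item every base relation in $\xi$ belongs to the language of some $H_i$ with $i\in I_0$;
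\item $W_c$ contains each tuple to which $c$ is applied in $\xi(w)$.
\end{itemize}
Choose data that cover $\phi(b,a)$ and such that, for every $u\in W_c$, they cover $\chi_c(u)$ and $B$ contains the values of all subterms of $t_c(u)$. This is possible by downward recursion on levels, because $\chi_c$ only involves colourings of lower level.

Choose $q$ as in \S\ref{graft}, and $p\geq q$ large enough for Lemma~\ref{base}(ii) to apply on the base sort to each $H_i$, $i\in I_0$. The elements of $B_p\cap A$ are values of terms in $a$ and a finite tuple $e$ of periodic elements. Let $\theta(y,z)$ record the following about these terms and the variables $z$:
\begin{itemize}
\item which of them are equal;
\item all equations $f(u)=v$ between them, for function symbols $f$ of $L_\s$;
\item the truth values on them of the relations of $H_i$ for $i\in I_0$, and of the colourings $c$ with $W_c\neq\emptyset$.
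\end{itemize}
Let $\rho$ be the formula \eqref{perform} built from $\theta$ and periodicity equations for $e$. Then $N\models\rho(a)$.

Suppose that $M\models U_\s$, $m\neq0$ and $M^{[m]}\models\rho(a')$. We will construct an extension $M'\models U_\s$ of $M$ satisfying $\psi^{[m]}(a')$. Applied to existentially closed $M$, this proves the proposition.

\smallskip
\emph{The underlying set.} Use witnesses to $\rho$ to identify $B_p\cap A$ with a subset of $M$, and $a$ with $a'$. Let $O$ be the closure of $B\setminus A$ under $\tau^{\pm1}$ and $s^{\pm1}$. It is disjoint from $A$. Form the graft $M'$, and put $s(j,u)=(j,su)$. No element of $M'\setminus M$ is periodic. Indeed, $\s^k(j,u)=s^l(j,u)$ with $k\neq0$ would give $m\mid k$ and $\tau^{k/m}u=s^lu$, so $u\in A$. From \eqref{one} and \eqref{two} we get:

\smallskip
\noindent$(*)$ If $u,v$ are tuples from $B$, $u$ is not contained in $A$, and $\s^ju=v$ in $M'$, then there is $i$ such that $\s^j=\tau^i$ on all of $B$. In particular $\tau^iu=v$ in $N$.

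\smallskip
\emph{Projections and base relations.} Let $\pi$ be a projection. If $u\in B\setminus A$ and the value $\pi u$ in $N$ lies in $B$, put $\pi(\s^ju)=\s^j(\pi u)$ for all $j$. By $(*)$ this is well defined. The remaining new $\s$-orbits are infinite, so on each we may choose one value of $\pi$ arbitrarily and extend equivariantly. Define the base relations by Lemma~\ref{base}, using (ii) for $i\in I_0$ and (i) for the other indices; the proof of (i) needs no condition on the depth.

\smallskip
\emph{Colourings.} We define these by induction on level, so that they are $\s$-invariant, satisfy their axioms, and agree with $N$ on the sets $W_c$. Fix $c$. By induction, for $u\in W_c$ the formula $\chi_c(u)$ has the same truth value in $M'$ as in $N$.

Tuples from $M$ keep their colours. For those in $W_c$, this agrees with $N$ by the choice of $\rho$. Let $Z$ be the set of the remaining tuples in the domain of $c$. It is invariant under $\s$ and $t_c$. Suppose that $x\in Z$ and $t_cx=\s^jx$. Then $j\neq0$, and $t_c^kx=\s^{jk}x$ for all $k$. Taking $k$ to be the order of the permutation of coordinates in $t_c$, we find that every entry of $x$ is periodic. This is impossible, as some entry lies outside $M$.

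For $u\in W_c\cap Z$, give every $\s^ju$ the colour that $u$ has in $N$. This is well defined by $(*)$. Suppose that $u,v\in W_c\cap Z$, that $M'\models\chi_c(u)$, and that $\s^jt_cu=v$. Then $N\models\chi_c(u)$. The tuple $t_cu$ lies in $B$ and is the same in both structures, so $(*)$ shows that $v$ is in its $\tau$-orbit. Hence $c(v)=c(t_cu)\neq c(u)$ in $N$. Lemma~\ref{colour}, with $Y$ the subset of $Z$ defined by $\chi_c$, now extends $c$ to $Z$.

\smallskip
Thus $M'\models U_\s$. Since $\phi(b,a)$ is covered, it holds in $(M')^{[m]}$.
\end{proof}

\begin{proposition}\label{qe}
Let $U$ be a coloured extension of $U_0$.
\begin{enumerate}
\item[(i)] Every model of $(U_0)_\s$ is the base sort of a model of $U_\s$.
\item[(ii)] $U$ has a model companion $T$, which is complete and eliminates quantifiers.
\item[(iii)] Every model of $U_\s$ extends to a model of $T_\s$.
\end{enumerate}
\end{proposition}

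\begin{proof}
(i) Let each tag sort be $\ZZ^2$, with $\s$ and $s$ the two unit translations, and choose the projections equivariantly. No tag is periodic, and every twist has a tag coordinate. So, as in the previous proof, Lemma~\ref{colour} provides the colourings.

(ii) Repeat the proof of Proposition~\ref{periodic} without the automorphism. Now $A$ is generated by $a$ alone, $\rho$ is a quantifier free description of $B\cap A$, the set $O$ is the closure of $B\setminus A$ under $s^{\pm1}$, and $M'=M\sqcup O$. The base relations are given by strong amalgamation, and the colourings by Lemma~\ref{colour} with $\s$ the identity. We find that any tuple satisfying an existential $L$-formula $\psi$ in a model of $U$ satisfies a quantifier free formula that implies $\psi$ in all existentially closed models of $U$. By compactness, $\psi$ is equivalent in these models to a finite disjunction of such formulas. Hence the theory $T$ of the existentially closed models eliminates quantifiers and is the model companion of $U$. It is consistent by (i), and complete because the language has no atomic sentences.

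(iii) Embed the underlying $L$-structure in a sufficiently homogeneous model of $T$. By quantifier elimination $\s$ is a partial elementary map, so it extends to an automorphism.
\end{proof}

In particular $U_0$ has a model companion, which we denote by $T_0$. When $I$ is a singleton this is the theory of the Fra\"iss\'e limit of the finite models of $U_0$. In general it is the generic superposition of such theories.

\section{The model companion}

We define coloured extensions $U_0\subseteq U_1\subseteq\cdots$ in countable languages $L_0\subseteq L_1\subseteq\cdots$. Suppose that $U_n$ has been defined, and write $C_n=C(U_n)$.

First, for each universal $(L_n)_\s$-formula $\psi(z_1,\dots,z_k)$, add a tag sort $D_\psi$ with projections $\pi=(\pi_1,\dots,\pi_k)$ to the sorts of $z_1,\dots,z_k$. Call the resulting language and theory $L_n^+$ and $U_n^+$. A tag $d\in D_\psi$ with $\s^md=sd$ is intended to witness $\psi^{[m]}(\pi d)$. Accordingly, let $P_n$ consist of $(U_n^+)_\s$, $C_n$ and the sentences
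$$\forall d\in D_\psi\,\big(\s^md=sd\ \to\ \psi^{[m]}(\pi d)\big),\qquad m\neq0.$$
If $M\models P_n$, then $M^{[m]}\models P_n$ for all $m\neq0$.

Next, let $t$ be a twist of a product of sorts of $L_n^+$, and $\chi(x)$ a quantifier free $L_n^+$-formula on that product. Call the pair $(t,\chi)$ \emph{forbidden} if
$$P_n\vdash\forall x\,\big(\s x=tx\ \to\ \neg\chi(x)\big).$$
We obtain $U_{n+1}$ from $U_n^+$ by adding, for each forbidden pair, a colouring $c$ of level $n+1$ with $(t_c,\chi_c)=(t,\chi)$. Although $\s$ was used to select the pairs, it does not occur in $U_{n+1}$.

The first lemma says that these colourings enforce the intended meaning of the tags.

\begin{lemma}\label{sound}
If $N\models(U_{n+1})_\s$, then the $(L_n^+)_\s$-reduct of $N$ extends to a model of $P_n$.
\end{lemma}

\begin{proof}
Let $N_0$ be the $(L_n)_\s$-reduct of $N$. Let $\Sigma$ consist of $C_n$, the quantifier free diagram of $N_0$, and the sentences $\psi^{[m]}(\pi d)$ for all $d\in D_\psi(N)$ and $m$ with $\s^md=sd$. Here $\pi d$ is a tuple of constants from $N_0$. A model of $\Sigma$, together with the sorts $D_\psi(N)$, is the required extension. So we prove that $\Sigma$ is finitely satisfiable.

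A finite part that involves no tags holds in an existentially closed extension of $N_0$. Consider one that involves tags $d_1,\dots,d_k$, where $k\geq1$, $d_i\in D_{\psi_i}$ and $\s^{m_i}d_i=sd_i$. Put $d=(d_1,\dots,d_k)$ and $a=(\pi d_1,\dots,\pi d_k)$. It suffices to show that, for every existential formula $\eta(z_1,\dots,z_k)$ true of $a$ in $N_0$, the formula
\begin{equation}\label{goal}
\eta(z_1,\dots,z_k)\wedge\bigwedge_i\psi_i^{[m_i]}(z_i)
\end{equation}
is consistent with $C_n$. By Proposition~\ref{periodic} there is a periodic formula $\rho$, true of $a$ in $N_0$, that implies $\eta$ modulo $C_n$. Write it as in \eqref{perform}, and let $e$ be a tuple of witnesses.

Each entry $w$ of $(d,e)$ satisfies an equation $\s^hw=s^lw$ with $h\geq1$. For the entries of $e$ we use the equations in $\rho$. For $d_i$ we take $h=|m_i|$ and $l=\pm1$, according to the sign of $m_i$. Replace each $w$ by the block $(w,\s w,\dots,\s^{h-1}w)$, and let $t$ act on the corresponding block of variables by
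$$(x_0,\dots,x_{h-1})\mapsto(x_1,\dots,x_{h-1},s^lx_0).$$
The block of $d_1$ shows that $t$ is a twist. The equation $\s x=tx$ says exactly that $x$ arises in this way from a tuple $(d',e')$ satisfying the same periodicity equations. It implies $\s^jx=t^jx$ for all $j\in\ZZ$. Since $\s$ commutes with the function symbols, there is therefore a quantifier free $L_n^+$-formula $\chi(x)$ that is equivalent to $\theta(e',\pi d'_1,\dots,\pi d'_k)$ whenever $\s x=tx$.

The formula $\s x=tx\wedge\chi(x)$ has a solution in $N$. If $(t,\chi)$ were forbidden, its colouring would satisfy $c(x)\neq c(\s x)$ at this solution, although $\s$ is an automorphism of $N$. So the pair is not forbidden, and the formula has a solution in a model of $P_n$. In that model the tuple $(\pi d'_1,\dots,\pi d'_k)$ satisfies $\rho$, and hence $\eta$. It satisfies the rest of \eqref{goal} because $\s^{m_i}d_i'=sd_i'$.
\end{proof}

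The second lemma says that the colourings never prevent us from adding a truthful tag. Let $E_n$ be the set of sentences
$$\forall z\,\Big(\psi^{[m]}(z)\ \leftrightarrow\ \exists d\in D_\psi\,(\s^md=sd\wedge\pi d=z)\Big),$$
for $\psi$ a universal $(L_n)_\s$-formula and $m\neq0$. Each is equivalent to a $\forall\exists$-sentence, and $E_n$ is closed under $\phi\mapsto\phi^{[m]}$.

\begin{lemma}\label{complete}
Every model $N$ of $(U_{n+1})_\s$ extends to a model of $(U_{n+1})_\s\cup C_n\cup E_n$.
\end{lemma}

\begin{proof}
Extend the $(L_n^+)_\s$-reduct of $N$ to a model of $P_n$, by Lemma~\ref{sound}. Whenever $\psi^{[m]}(a)$ holds there, add new elements $(d_j)_{j\in\ZZ}$ to $D_\psi$, with
$$\s d_j=d_{j+1},\qquad sd_j=d_{j+m},\qquad \pi d_j=\s^ja.$$
Call the result $N'$. The sorts of $L_n$ have not changed, $\psi^{[m]}(\s^ja)$ holds for all $j$, and $\s^kd_j=sd_j$ only for $k=m$. So $N'\models P_n\cup E_n$.

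It remains to extend the colourings of level $n+1$ from $N$ to $N'$. Let $(t,\chi)$ be forbidden. The tuples not contained in $N$ form a set invariant under $\s$ and $t$. If one of them satisfied $\chi(x)$ and $tx=\s^mx$, then $m\neq0$, and $(N')^{[m]}$ would be a model of $P_n$ with a solution of $\s x=tx\wedge\chi(x)$. There is no such model, so Lemma~\ref{colour} applies.
\end{proof}

The union $U=\bigcup_nU_n$ is a coloured extension of $U_0$. From now on $T$ denotes its model companion, given by Proposition~\ref{qe}.

\begin{theorem}\label{main}
Let $U_0$ be the union of countably many local theories in disjoint languages, and let $T$ be constructed as above. Then $T$ is a countable complete theory with quantifier elimination, and $TA$ exists. It is axiomatized by
$$U_\s\cup\bigcup_{n<\omega}E_n.$$
\end{theorem}

\begin{proof}
We first show by induction that $E_j\subseteq C_n$ for $j<n$. Assume this for $n$, and let $M$ be an existentially closed model of $(U_{n+1})_\s$. By Lemma~\ref{complete}, $M$ extends to a model of $(U_{n+1})_\s$ satisfying $E_0\cup\dots\cup E_n$. These sentences are $\forall\exists$, so they hold in $M$. Being closed under $\phi\mapsto\phi^{[m]}$, they hold in each $M^{[m]}$. Thus they belong to $C_{n+1}$.

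Let $T^*$ be the displayed theory. By Lemma~\ref{complete} and the previous paragraph, for each $n$ the $(L_{n+1})_\s$-reduct of a model of $U_\s$ extends to a model of $(U_{n+1})_\s\cup E_0\cup\dots\cup E_n$. By compactness, every model of $U_\s$, and in particular every model of $T_\s$, extends to a model of $T^*$. Conversely, every model of $T^*$ extends to a model of $T_\s$ by Proposition~\ref{qe}(iii).

Finally, every universal formula belongs to some $(L_n)_\s$, and $E_n$ makes it equivalent to an existential formula. So $T^*$ is model complete.
\end{proof}

\section{Basic model theory of $T$}

We now check that $T$ is close to the theory $T_0$ we started from.

\begin{proposition}\label{props}
\
\begin{enumerate}
\item[(i)] The base sort of a model of $T$ is a model of $T_0$, and every $\emptyset$-definable relation on it is $\emptyset$-definable in $T_0$.
\item[(ii)] Every model of $(U_0)_\s$ embeds in the base sort of a model of $TA$.
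\item[(iii)] For $n\geq3$, $T$ has $\SOP_n$ if and only if $T_0$ does.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Let $M\models T$. Any extension of its base sort to a model of $U_0$ gives an extension of $M$ to a model of $U$: keep the tag sorts, and colour the new tuples by Lemma~\ref{colour} with $\s$ the identity. So the base sort is an existentially closed model of $U_0$. The second statement follows from quantifier elimination, since no function symbol has domain $X$ and every colouring has a tag coordinate.

(ii) This follows from Proposition~\ref{qe}(i) and the proof of Theorem~\ref{main}.

(iii) One direction is given by (i). For the other, assume that $T_0$ does not have $\SOP_n$; we verify the condition of Fact~\ref{cyclic} for $T$. Let $(a_i)$ be an indiscernible sequence. Enlarging the tuples, we may assume that $a_i$ enumerates a substructure $A_i$. By indiscernibility, any two of the $A_i$ meet exactly in the set $K$ of entries that are constant along the sequence. As all functions are unary, $A_0\cup A_1$ and $Z=A_1\cup\dots\cup A_n$ are closed under them. Let $f_i\colon A_0\cup A_1\to Z$ send $(a_0,a_1)$ to $(a_i,a_{i+1})$ for $1\leq i<n$, and to $(a_n,a_1)$ for $i=n$. These maps preserve the functions. We redefine the relations on $Z$ so that $Z\models U$ and each $f_i$ is an embedding.

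By Fact~\ref{cyclic} for $T_0$, the type of the base parts of $(a_0,a_1)$ has a cycle $(b_1,\dots,b_n)$. Using strong amalgamation, replace each $b_i$ in turn by a realization of its type over its two neighbours whose nonconstant entries avoid all the other $b_j$. The $b_i$ then meet only in their constant entries, and they provide the base relations on $Z$.

Give a tuple in the image of $f_i$ the colours of its preimage. Since $n\geq3$, two of these images meet in $K$ or in a single $A_j$, so this is consistent. The axioms for the colourings hold on each image. For each $c$, the remaining tuples form a $t_c$-invariant set, which we colour so that $c(x)\neq c(t_cx)$ throughout. Now embed $Z$ in a model of $T$. By quantifier elimination, this gives a cycle of length $n$ for $tp(a_0,a_1)$.
\end{proof}

\begin{remark}
Models of a local theory have a canonical amalgam, the free one in case (F) and the one with fewest relations in case (H). It follows that $(T_0)_\s$ has the amalgamation property. By \cite[Theorem 3.3]{Ki}, $T_0A$ therefore does not exist when $T_0$ is unstable. Proposition~\ref{props}(ii) shows that the passage to $T$ removes this obstruction without discarding any automorphism.
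\end{remark}

\begin{remark}\label{onesort}
The use of many sorts is inessential. Replace the sorts by disjoint unary predicates, extend the functions by the identity, and add infinitely many further disjoint infinite predicates $Z_k$ carrying no structure. To the translation of $TA$ add that $\s$ has infinitely many orbits of each finite size on each $Z_k$.

Every model of the new $T_\s$ extends to a model of this theory, as elements lying in no predicate can be left alone. Given finitely many symbols, including the predicates for the sorts they involve, the reduct of a model to these symbols and $\s^{\pm1}$ is a disjoint union of two parts. One is a reduct of a model of $TA$. The other is a set with a permutation having infinitely many orbits of each finite size, and such permutations have a model complete theory. Hence every embedding between models is elementary. The same argument without $\s$ shows that the one-sorted version of $T$ is complete and model complete. It has the same $\SOP_n$ properties as $T$, since each formula involves only finitely many sorts and a pure set.
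\end{remark}

\section{The threshold in the strong order hierarchy}

We turn to the obstruction. Let $S$ be an arbitrary model complete theory in a language $L$, and $(M,\s)\models S_\s$. For an $L(M)$-formula $\phi(x,y)$, let $G_\phi$ be the graph on tuples from $M$ with an edge from $a$ to $b$ when $M\models\phi(a,\s b)$. Its loops are the solutions of $\phi(x,\s x)$. A \emph{definable colouring} of $G_\phi$ is a partition of the vertices into finitely many $L(M)$-definable sets, none of which contains an edge.

\begin{lemma}\label{loop}
The formula $\phi(x,\s x)$ has a solution in some model of $S_\s$ extending $(M,\s)$ if and only if $G_\phi$ has no definable colouring.
\end{lemma}

\begin{proof}
Write $\theta^\s$ for the result of applying $\s$ to the parameters of $\theta$. The set defined by $\theta$ contains no edge if and only if
$$M\models\neg\exists xy\,\big(\phi(x,y)\wedge\theta(x)\wedge\theta^\s(y)\big).$$
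Since $S$ is model complete, a definable colouring remains one in every extension, and so it excludes loops there.

If there is no definable colouring, then the partial type
$$\{\phi(x,y)\}\cup\{\theta(x)\leftrightarrow\theta^\s(y)\colon\theta\in L(M)\},$$
which is also used in \cite{BS}, is finitely satisfiable. Indeed, some cell of the partition generated by finitely many formulas $\theta$ contains an edge $(a,b)$, and then $(a,\s b)$ satisfies the corresponding conditions. Let $(a',b')$ realize this type in a sufficiently homogeneous elementary extension. Then $\s\cup\{a'\mapsto b'\}$ is elementary, and so it extends to an automorphism.
\end{proof}

\begin{proposition}\label{chrom}
Suppose that $SA$ exists. For each $L$-formula $\phi(x,y,z)$ there is $k$ with the following property. If $(M,\s)\models S_\s$ and $\phi(x,\s x,a)$ has no solution in any extension, then $G_{\phi(x,y,a)}$ has chromatic number at most $k$.
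\end{proposition}

\begin{proof}
By Lemma~\ref{loop}, in a model of $SA$ each graph $G_{\phi(x,y,a)}$ without loops has a definable colouring. For fixed formulas $\theta_1(x,w),\dots,\theta_l(x,w)$, the existence of a value of $w$ for which they give such a colouring is a first order condition on $a$. By compactness finitely many such lists suffice, and we let $k$ bound their lengths. For general $(M,\s)$, pass to an extension that is a model of $SA$ and restrict the colouring.
\end{proof}

\begin{corollary}\label{cycles}
Suppose that $SA$ exists. A formula with an infinite chain in a model of $S$ has cycles of all sufficiently large lengths in that model.
\end{corollary}

\begin{proof}
Write the formula as $x<y$; it need not be transitive. In an elementary extension, choose a chain $(a_i)_{i\in\ZZ}$ indiscernible over the parameters of $<$, and an automorphism $\s$ that fixes these parameters and sends $a_i$ to $a_{i+1}$. Following \cite{KS}, consider
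$$\phi_n(x,y)\colon\quad a_0<y\ \wedge\ y<x\ \wedge\ x<a_n.$$
These are instances of one formula, to which Proposition~\ref{chrom} assigns a bound $k$. There is an edge of $G_{\phi_n}$ from $a_i$ to $a_j$ whenever $0\leq j$ and $j+1<i<n$. So the $a_{2i}$ with $0\leq2i<n$ form a clique. For $n>2k$, it follows that $\phi_n(x,\s x)$ has a solution $b$ in some extension. Applying powers of $\s$ to $a_0<\s b$ and $\s b<b$, we obtain
$$a_n<\s^{n+1}b<\s^nb<\dots<b<a_n.$$
This is a cycle of length $n+3$, and by model completeness the original model contains one.
\end{proof}

To realize the individual levels of the hierarchy we use the following.

\begin{fact}[\cite{Co}]\label{ury}
For $n\geq3$, the theory of the Fra\"iss\'e limit of the finite metric spaces with distances in $\{0,1,\dots,n\}$ has $\SOP_n$ and does not have $\SOP_{n+1}$.
\end{fact}

\begin{theorem}\label{threshold}
Among complete and model complete theories, the following hold.
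\begin{enumerate}
\item[(i)] If $T$ has the fully finite strong order property, then $TA$ does not exist.
\item[(ii)] There is a countable $T$ for which $TA$ exists, which has the strong order property witnessed by a type in two single variables, and which exhibits every pair $(\bA,\F)$ with $\F$ finite. In particular it has $\TP_2$, $\SOP_n$ for all $n$, and $\IP_k$ for all $k$.
\item[(iii)] For each $n\geq3$ there is a countable $T$ for which $TA$ exists, which has $\SOP_n$, and which does not have $\SOP_{n+1}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (i) follows from Corollary~\ref{cycles}. Part (iii) follows from Theorem~\ref{main}, Proposition~\ref{props}(iii) and Fact~\ref{ury}.

For (ii), note that up to isomorphism there are countably many pairs $(L,\F)$ as in Proposition~\ref{forb}. Let $U_0$ be the union of the theories $H_\F$, written in disjoint languages, and let $T$ be given by Theorem~\ref{main}.

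Let $(\bA,\F)$ be a pair with $\F$ finite. Each member of $\F$ has a connected component that does not map to $\bA$. Replacing it by that component, we may assume that $\F$ is as in Proposition~\ref{forb}. Then $\bA$ expands to a model of $H_\F$. It expands further to a model of $U_0$, because by strong amalgamation every nonempty set carries a model of each local theory. By Proposition~\ref{props}(ii), applied with the identity automorphism, $\bA$ embeds in the base sort of a model of $T$. The $L$-reduct of that sort is $\F$-free, so $T$ exhibits $(\bA,\F)$.

Finally, let $R_n$ be the edge relation in the copy of $H_\F$ for which $\F$ consists of the directed cycles of length at most $n$. There is a model of $U_0$ on $\omega$ in which every $R_n$ is the usual order, and it embeds in a model of $T$. So the type $\{R_n(x,y)\colon n\geq1\}$ has an infinite chain. It has no cycle, since $R_n$ has none of length $n$.
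\end{proof}

\begin{remark}
The theories in Theorem~\ref{main} have infinite languages, and we make no claim that they or their companions are decidable. We also do not characterize all theories that have an expansion as in Theorem~\ref{main} and Proposition~\ref{props}(ii). The bound on chromatic numbers in Proposition~\ref{chrom} is necessary for such an expansion to exist. We do not know whether it is sufficient.
\end{remark}

\end{document}
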